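\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{rem}{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cat}{\mathscr}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[On strict quantization of moduli spaces]{On strict quantization of moduli spaces of flat connections and integrality of the level}
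\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of flat connections on a surface has a deformation quantization depending analytically on a parameter $h$. We determine when it can be represented by Hilbert space operators whose norms tend to the classical supremum norms. For every compact, simple, simply connected group, and in genus at least three, this is possible along a sequence $h_n\to0$ if and only if $1/h_n$ is an integer for all large $n$. At these values the Reshetikhin--Turaev representations give a strict quantization of the whole singular moduli space, equivariant under the mapping class group. The integrality of the Chern--Simons level is thus a consequence of deformation quantization and positivity.
\end{abstract}
\maketitle

\section{Introduction}

The starting point of this paper is a difference between two ways of quantizing the moduli space $\cM$ of flat $K$-connections on a surface, where $K$ is a compact, simple, simply connected Lie group. The star product which Li-Bland and \v Severa \cite{LBS} obtain from a Drinfeld associator treats $\hbar$ as a variable. Chern--Simons theory \cite{Witten} produces Hilbert spaces, but only for $\hbar=2\pi ih$ with $1/h$ an integer, the shifted level. This condition is imposed at the outset, for the sake of gauge invariance. We show that it is already contained in the deformation quantization. \emph{In genus at least three, the quantized algebra has Hilbert space representations with classical limit $C(\cM)$ along a sequence $h_n\to0$ if and only if $1/h_n$ is an integer for all large $n$} (Theorems \ref{thm:exist} and \ref{thm:level}). The Hilbert spaces may be infinite-dimensional, and no trace is assumed.

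Alekseev, Grosse and Schomerus \cite{AGS} quantized $\cM$ using quantum groups, and Andersen, Mattes and Reshetikhin \cite{AMR} did so using links. Ben-Zvi, Brochier and Jordan \cite{BZBJ} recovered the first construction from factorization homology, which Cooke \cite{Cooke} identified with skein theory. Karlsson, Keller, M\"uller and Pulmann \cite{KKMP} related it to the star product of \cite{LBS} (see also \cite{Pulmann}). We shall use skeins. Alekseev and Schomerus \cite{AS} classified the unitary representations of a truncated version of the algebra, whose definition requires an integer level.

Andersen \cite{Andersen} applied Berezin--Toeplitz quantization to the smooth (coprime) moduli spaces for $SU(n)$. The operators defined by skeins were studied at large level, for $SU(2)$, by March\'e and Narimannejad \cite{MN}, March\'e and Paul \cite{MP}, and Detcherry \cite{Detcherry}. Theorem \ref{thm:exist} gives the limit of their operator norms for all groups and all skeins.

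Fedosov \cite{Fedosov} derived asymptotic integrality conditions for operator representations of star products on compact symplectic manifolds, under assumptions on the trace, and Hawkins \cite{Hawkins} found an obstruction for the sphere. The exact condition proved here is closer in spirit to the theorems of Jones \cite{Jones} and Wenzl \cite{Wenzl88}, where positivity fails as soon as a quantum dimension changes sign. They assume positivity on algebras of open strands. We assume it only for gauge invariant observables, and on a torus this gives no restriction on $h$ (Example \ref{ex:torus}).

We proceed as follows. A virial argument shows that the classical limit of a family of representations is invariant under Hamiltonian flows. Together with the unitarity of the Reshetikhin--Turaev theory this gives existence. For the converse we use one handle of the surface to express an open strand through invariant observables. This shows that the spectrum of a Wilson loop is stable under certain shifts of size $h$, and that the associated ratios of Weyl denominators are almost non-negative. We then follow these shifts to each wall of the Weyl alcove. A second handle allows us to take of the order of $1/h$ steps without accumulating errors.

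Two questions are left open. We do not prove that integrality is necessary in genus two, and we do not prove that the representation at an integer level is unique. We only show that all the eigenvalues which Chern--Simons theory predicts for a non-separating Wilson loop do occur.

\section{Skein algebras and moduli spaces}\label{sec:skein}

Let $G$ be the complexification of $K$, with Lie algebra $\g$, simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_1,\dots,\omega_r$, highest root $\theta$ and Weyl vector $\rho$. We identify the real span $\mathfrak t$ of the roots with its dual by the invariant inner product with $(\theta,\theta)=2$.

Let $\cO$ be the ring of convergent power series in $h$, with the conjugation fixing $h$. Let $\cat C$ be the category of finite direct sums of tensor products of the Weyl modules $V_\lambda$ of $U_q\g$, with scalars extended to $\cO$ by $q^{(\mu,\nu)}=e^{\pi ih(\mu,\nu)}$. It is a ribbon category, every object is a direct sum of $V_\lambda$'s, and $\Hom(V_\lambda,V_\mu)=\delta_{\lambda\mu}\cO$. Modulo $h$ it is the category of finite-dimensional $K$-modules. Its $h$-adic completion is equivalent to the Drinfeld category of these modules with $\hbar=2\pi ih$ \cite{Drinfeld}. It is also Hermitian \cite{Kirillov,Wenzl98}: there is an antilinear adjoint $f\mapsto f^*$ on morphisms, which corresponds to the reflection of ribbon graphs and is the usual adjoint at $h=0$.

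Let $\Sigma$ be a compact connected oriented surface with a base point $p$. We denote by $\Sk(\Sigma;V,W)$ the $\cO$-module spanned by $\cat C$-colored ribbon graphs in $\Sigma\times[0,1]$, with an end of color $V$ at $(p,0)$ and an end of color $W$ at $(p,1)$, modulo isotopy and the local relations of $\cat C$. Skeins are composed by stacking, the left factor being on top. The adjoint of a skein is its reflection in $\Sigma\times\{1/2\}$, with the coupons replaced by their adjoints. In particular $\Sk(\Sigma)=\Sk(\Sigma;1,1)$ is a $*$-algebra.

If we set $h=0$, we can evaluate a skein $X$ on any flat connection. We call the resulting function $\sigma X$ the \emph{symbol} of $X$. For $X\in\Sk(\Sigma)$ it is a continuous function on
$$\cM(\Sigma)=\Hom(\pi_1\Sigma,K)/K.$$
A point of $\cM(\Sigma)$ is \emph{regular} if its stabilizer is the center of $K$. We shall use the following known facts.

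\begin{itemize}
\item If $\partial\Sigma\neq\emptyset$ and $\pi_1\Sigma$ is free of rank $e$, then fusing the strands in each handle gives
\begin{equation}\label{eq:PW}
\Sk(\Sigma;V,W)\cong\bigoplus_{\lambda_1,\dots,\lambda_e}\Hom_{\cat C}(V,\,W\otimes V_{\lambda_1}\otimes V_{\lambda_1}^*\otimes\dots\otimes V_{\lambda_e}\otimes V_{\lambda_e}^*)
\end{equation}
\cite{BZBJ,Cooke}. The same holds for any handlebody with marked points on its boundary. This $\cO$-module is free. By the Peter--Weyl theorem, $\sigma$ identifies its reduction modulo $h$ with the space of equivariant polynomial maps $G^e\to\Hom(V,W)$.

\item The map $\sigma:\Sk(\Sigma)\to C(\cM(\Sigma))$ is a $*$-homomorphism whose image is dense and finitely generated. For all $X,Y\in\Sk(\Sigma)$ there is a $Z$ with
\begin{equation}\label{eq:Dirac}
XY-YX=2\pi ih\,Z,\qquad \sigma Z=\{\sigma X,\sigma Y\},
\end{equation}
where $\{\,,\,\}$ is the Atiyah--Bott--Goldman bracket, suitably normalized \cite{AMR,RS,BZBJ}.

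\item The regular points form a Poisson manifold, whose cotangent spaces are spanned by differentials of symbols. Its symplectic leaves are the connected components of the sets on which the conjugacy classes of the boundary holonomies are fixed \cite{AMM,AKM}. If $\Sigma$ is closed of genus at least two, the regular points form a single leaf, which is dense in $\cM(\Sigma)$ \cite{Ramanathan,Huebschmann}.

\item The commutator map $K^2\to K$ is onto \cite{Goto}, and its fibres are connected \cite[Theorem 7.2]{AMM}. The regular points of $K^2$ form a dense open set.
\end{itemize}

\section{Unitary models and their classical limits}

Let $h_n$ be a sequence of positive numbers tending to $0$. (Reversing the orientation of $\Sigma$ changes the sign of $h$, so positivity is no restriction.) An element of $\cO$ can be evaluated at $h_n$ only for large $n$, which leads to the following definition.

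\begin{defn}
A \emph{unitary model} of $\Sk(\Sigma)$ along $(h_n)$ consists of non-zero Hilbert spaces $H_n$ and, for every $X\in\Sk(\Sigma)$, of bounded operators $\pi_n(X)$ on $H_n$, such that each of the identities
$$\pi_n(aX+Y)=a(h_n)\pi_n(X)+\pi_n(Y),\quad \pi_n(XY)=\pi_n(X)\pi_n(Y),$$
$$\pi_n(X^*)=\pi_n(X)^*,\quad \pi_n(1)=1$$
holds for all large $n$ (depending on $a\in\cO$, $X$ and $Y$). The model is \emph{strict} if
$$\lim_n\|\pi_n(X)\|=\sup_{\cM(\Sigma)}|\sigma X|\quad\text{for all }X.$$
It is \emph{dominated} if $\limsup_n\|\pi_n(X)\|\le\sup|\sigma X|$ for all $X$.
\end{defn}

A strict model makes the $C^*$-algebras $B(H_n)$ and $C(\cM(\Sigma))$ into a continuous field, in which Dirac's condition holds by \eqref{eq:Dirac}. It is thus a strict quantization of $\cM(\Sigma)$, as in \cite{Rieffel,Landsman}, whose product is that of the skein algebra.

\begin{example}\label{ex:torus}
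Let $K=SU(2)$ and let $\Sigma$ be the torus. The skein algebra is the even part of a quantum torus \cite{FG}, and the $C^*$-completions of quantum tori form a continuous field over all real $h$ \cite{Rieffel}. Strict models thus exist along every sequence $(h_n)$.
\end{example}

Let $\omega$ be a free ultrafilter on $\mathbb N$. If the sequences $\|\pi_n(X)\|$ are bounded, they define a $*$-homomorphism $\pi_\omega$ from $\Sk(\Sigma)$ to the $C^*$-ultraproduct $\prod_\omega B(H_n)$, with $\pi_\omega(h)=0$. If the model is dominated, $\pi_\omega$ factors through $\sigma$ and extends to $C(\cM(\Sigma))$. The kernel of the extension consists of the functions vanishing on a non-empty closed set
$$\cX_\omega\subset\cM(\Sigma),$$
which we call the \emph{support}. The model is strict if and only if $\cX_\omega=\cM(\Sigma)$ for every $\omega$. If $Y=Y^*$ then
\begin{equation}\label{eq:bottom}
\lim_\omega\,\min\operatorname{spec}\pi_n(Y)=\min_{\cX_\omega}\sigma Y.
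\end{equation}
Since $*$-homomorphisms are completely positive, a self-adjoint matrix over $\Sk(\Sigma)$ with non-negative symbol is represented in a dominated model by operators bounded below by $-o(1)$.

\begin{prop}\label{prop:leaves}
If the support of a dominated model contains a regular point, then it contains the symplectic leaf through that point.
\end{prop}
\begin{proof}
Real generators $f_1,\dots,f_d$ of the algebra of symbols embed $\cM(\Sigma)$ in $\R^d$. Let $f=\sigma X$ be a real symbol. Writing the functions $\{f,f_i\}$ as polynomials in the generators, we extend the Hamiltonian vector field of $f$ to a polynomial vector field $v$ on $\R^d$.

Let $b\in\R^d$ and let $a$ be a point of $\cX_\omega$ nearest to $b$. We claim that
\begin{equation}\label{eq:tangent}
\la v(a),b-a\ra=0.
\end{equation}
Replacing $b$ by $(a+b)/2$, we may suppose that $a$ is the only nearest point. Choose $Y=Y^*$ with $\sigma Y=\sum_i(f_i-b_i)^2$. Let $t_n$ be the minimum of the spectrum of $\pi_n(Y)$, and choose unit vectors $\xi_n$ with $\|(\pi_n(Y)-t_n)\xi_n\|\le h_n^2$. The limit along $\omega$ of these vector states is a probability measure on $\cX_\omega$. By \eqref{eq:bottom} it is concentrated at $a$. On the other hand
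$$\la\xi_n,[\pi_n(X),\pi_n(Y)]\xi_n\ra=O(h_n^2),$$
so \eqref{eq:Dirac} gives $\{f,\sigma Y\}(a)=0$. This is \eqref{eq:tangent}.

Bony's theorem \cite[Th\'eor\`eme 2.1]{Bony} says that a closed set satisfying \eqref{eq:tangent} for all such pairs $a,b$ contains every integral curve of $v$ which meets it. The Hamiltonian vector fields of symbols span the tangent spaces of a leaf, so their flows connect any two of its points.
\end{proof}

\section{Strict quantization at integer levels}

Let $\kappa$ be an integer larger than the dual Coxeter number. The tilting modules at $h=1/\kappa$, modulo negligible morphisms, form a unitary modular category $\cat C_\kappa$ \cite{AP,Kirillov,Wenzl98}. Its simple objects are the $V_\lambda$ with $\lambda$ in
$$P_\kappa=\{\lambda\text{ dominant}:(\lambda+\rho,\theta)<\kappa\}.$$
Any finite collection of objects, morphisms and identities in $\cat C$ specializes to $\cat C_\kappa$ for large $\kappa$, compatibly with the adjoint.

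A unitary modular category defines a unitary TQFT \cite[Chapter IV]{Turaev}. It assigns a finite-dimensional Hilbert space to a closed surface $\Sigma$ with colored marked points, and an operator to a ribbon graph in $\Sigma\times[0,1]$. This assignment respects local relations, stacking and adjoints. In the absence of marked points we get a unitary model $\pi_\kappa$ of $\Sk(\Sigma)$ along the sequence $(1/\kappa)$, on the Reshetikhin--Turaev spaces $\cH_\kappa(\Sigma)$. Mapping classes $\phi$ act on these spaces by unitaries $u_\kappa(\phi)$, defined up to a phase, with $u_\kappa(\phi)\pi_\kappa(X)u_\kappa(\phi)^{-1}=\pi_\kappa(\phi X)$.

\begin{thm}\label{thm:exist}
Let $\Sigma$ be closed, of genus $g\geq2$. For every $X\in\Sk(\Sigma)$,
$$\lim_{\kappa\to\infty}\|\pi_\kappa(X)\|=\sup_{\cM(\Sigma)}|\sigma X|.$$
The matrix algebras $\End\cH_\kappa(\Sigma)$ thus form a strict quantization of $\cM(\Sigma)$, equivariant under the mapping class group.
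\end{thm}
\begin{proof}
A ribbon graph in $\Sigma\times[0,1]$ is a composition of surface braids and of single coupons (including cups and caps) accompanied by vertical strands. A braid acts unitarily, since its reflection is its inverse. A coupon acts through a $*$-functor on $\cat C_\kappa$, so its norm is at most its norm in $\cat C_\kappa$, which stays bounded as $\kappa\to\infty$. Hence $\|\pi_\kappa(X)\|$ is bounded and $\pi_\omega$ is defined.

Moreover, any loop $\beta$ on $\Sigma$ lifts to a knot $\beta_V$ of color $V$ which consists of a cup, a braid taking one of its two ends along $\beta$, and the adjoint cap. Therefore
\begin{equation}\label{eq:loop}
\|\pi_\kappa(\beta_V)\|\le\dim_qV\longrightarrow\dim V.
\end{equation}

By \eqref{eq:Dirac} the image of $\pi_\omega$ generates a commutative $C^*$-algebra. Let $\chi$ be one of its characters, and let $\Sigma^\circ$ be $\Sigma$ with a disk removed. The map $\Sk(\Sigma^\circ)\to\Sk(\Sigma)$ is onto, and $\chi$ gives a character of $\Sk(\Sigma^\circ)/(h)=\C[G^{2g}]^G$. This character is the evaluation at a homomorphism $\varrho:\pi_1\Sigma^\circ\to G$ with closed orbit, that is, one whose image has reductive Zariski closure.

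Let $V$ be a faithful $G$-module. The image of $\varrho$ spans a semisimple subalgebra of $\End V$, on which the trace form is non-degenerate. By \eqref{eq:loop} the trace is bounded on the image of $\varrho$, so this image is bounded, and after a conjugation it lies in $K$. The boundary of $\Sigma^\circ$ is contractible in $\Sigma$, so its holonomy has trace $\dim V$. Being unitary, it equals $1$. Thus $\chi$ is the evaluation at a point of $\cM(\Sigma)$, and the model is dominated.

It remains to find a regular point in the support. Let $\Omega_\kappa\in\cH_\kappa(\Sigma)$ be the normalized vector of an empty handlebody bounded by $\Sigma$. To compute $\pi_\kappa(X)\Omega_\kappa$ we push $X$ into the handlebody and expand it as in \eqref{eq:PW}. For large $\kappa$ the summands which occur are mutually orthogonal in $\cH_\kappa(\Sigma)$. Hence $\la\Omega_\kappa,\pi_\kappa(X)\Omega_\kappa\ra$ is the coefficient of the empty graph, evaluated at $h=1/\kappa$. By the Peter--Weyl theorem
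$$\la\Omega_\kappa,\pi_\kappa(X)\Omega_\kappa\ra\longrightarrow\int_{K^g}\sigma X,$$
where $K^g$, with the Haar measure, parametrizes the flat connections on the handlebody. The support therefore contains the image of $K^g$, which has regular points since $g\ge2$. By Proposition \ref{prop:leaves} it contains the dense leaf, so it is all of $\cM(\Sigma)$.
\end{proof}

\begin{cor}\label{cor:boundary}
If $\partial\Sigma\neq\emptyset$ then $\Sk(\Sigma)$ also has a strict model along $(1/\kappa)$.
\end{cor}
\begin{proof}
Glue a surface of genus two to each boundary circle, obtaining a closed surface $\hat\Sigma$. Every element of $K$ is a commutator, so $\cM(\hat\Sigma)\to\cM(\Sigma)$ is onto. The composition of $\Sk(\Sigma)\to\Sk(\hat\Sigma)$ with $\pi_\kappa$ is thus strict.
\end{proof}

\section{Meridians and difference operators}\label{sec:meridian}

This section is purely algebraic. Let $S$ be a torus with one hole, with the base point $p$ in a collar of its boundary. For $z\in\Sk(S)$ we write $z\cdot\id_V\in\Sk(S;V,V)$ for the union of $z$, drawn outside the collar, with a vertical strand at $p$. We first show that for a suitable $z$ this strand can be cut.

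\begin{prop}\label{prop:cut}
Suppose that the center of $K$ acts trivially on $V$, and let $m=\dim V$. There exist $b_1,\dots,b_m\in\Sk(S;1,V)$ and $z,Y_{ij}\in\Sk(S)$ such that
\begin{equation}\label{eq:cut}
\sum_{i,j}b_i\,Y_{ij}\,b_j^*=z\cdot\id_V,
\end{equation}
the symbol $\sigma z$ is not identically zero, and the matrix $\bigl(\overline{\sigma z}\;\sigma Y_{ij}\bigr)$ is non-negative at every point of $K^2$.
\end{prop}
\begin{proof}
Equivariant polynomial maps $K^2\to V$ take arbitrary values at a given regular point. We can thus choose the $b_i$ so that their symbols form a basis of $V$ on a dense open subset of $K^2$. The maps
$$Y\mapsto\sum b_iY_{ij}b_j^*\qquad\text{and}\qquad E\mapsto(b_i^*Eb_j)$$
between $\operatorname{Mat}_m(\Sk(S))$ and $\Sk(S;V,V)$ are then both injective modulo $h$.

Filter the modules \eqref{eq:PW} by $|\lambda_1|+|\lambda_2|$. Composition respects the filtration, because it tensors the strands running through each handle. Let $c$ bound the degrees of all $b_i$ and $b_i^*$. Let $a_k$ and $e_k$ be the ranks of the parts of degree at most $k$ of $\Sk(S)$ and $\Sk(S;V,V)$ respectively. The second injection gives $e_{k+2c}\le m^2a_{k+4c}$. As $a_k$ grows at most polynomially, there is a $k$ with
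$$e_{k+2c}\le m^2a_{k+4c}<(m^2+1)a_k.$$
The linear equation \eqref{eq:cut} therefore has a non-zero solution $(z,Y)$ of degree at most $k$. The modules are free, so after dividing by a power of $h$ the solution is non-zero modulo $h$. By the first injection, $\sigma z\neq0$.

Finally, let $\Gamma=(\sigma(b_i^*b_j))$ be the Gram matrix. On the dense set where it is positive definite, \eqref{eq:cut} gives $\overline{\sigma z}\;\sigma Y=|\sigma z|^2\,\Gamma^{-1}$.
\end{proof}

Let $R$ be the complexified representation ring of $K$. It is the polynomial ring in the characters $\chi_1,\dots,\chi_r$ of the modules $V_{\omega_j}$. We regard its elements as functions on $\mathfrak t$, the character of $U$ being $\chi_U(x)=\sum_\mu\dim U_\mu\,e^{2\pi i(\mu,x)}$. Put
$$\Delta(x)=\prod_{\alpha>0}\sin\pi(\alpha,x),$$
and define a difference operator by
\begin{equation}\label{eq:D}
(D_Uf)(x)=\sum_\mu\dim U_\mu\,\frac{\Delta(x+h\mu)}{\Delta(x)}\,f(x+h\mu).
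\end{equation}
By the Weyl character formula,
\begin{equation}\label{eq:eigen}
D_U\chi_{V_\lambda}=\chi_U\bigl(h(\lambda+\rho)\bigr)\,\chi_{V_\lambda},
\end{equation}
so $D_U$ acts on $R\otimes\cO$.

Let now $S\subset\Sigma$, and let $\gamma\subset\Sigma\setminus S$ be an oriented non-separating simple closed curve. Coloring $\gamma$ defines a $*$-homomorphism, the Wilson loop,
$$L:R\otimes\cO\to\Sk(\Sigma).$$
Let $U$ be a module on which the center of $K$ acts by a single character, and apply Proposition \ref{prop:cut} to $V=U\otimes U^*$. Choose a simple loop based at $p$ which meets $S$ only in the collar and crosses $\gamma$ once. Let $\hat b_i\in\Sk(\Sigma)$ be obtained by joining the two upper ends of $b_i$ by an arc of color $U$ running along this loop.

\begin{prop}\label{prop:meridian}
For a suitable direction of the loop, and for all $f\in R$,
\begin{equation}\label{eq:meridian}
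\sum_{i,j}\hat b_i\,Y_{ij}\,L(f)\,\hat b_j^*=z\,L(D_Uf).
\end{equation}
\end{prop}
\begin{proof}
Since $\gamma$ is disjoint from $S$, we can apply \eqref{eq:cut} inside the left hand side. We obtain $z$, the loop $L(f)$, and a circle of color $U$. This circle consists of an arc above $\gamma$, its mirror image below $\gamma$, and two vertical strands at $p$. It bounds a vertical disk which misses $z$ and which $\gamma$ pierces once, so it is a meridian of $\gamma$ with zero framing. A suitably oriented meridian of color $U$ acts on a strand of color $V_\lambda$ by the scalar $\chi_U(h(\lambda+\rho))$. It remains to use \eqref{eq:eigen}.
\end{proof}

The skeins $\hat b_j^*$ shift the eigenvalues of the Wilson loop by weights. (For curve operators in the $SU(2)$ theory this is familiar from \cite{MP,Detcherry}.) Let $\Lambda$ be the set of weights of $U\oplus U^*$. For $f\in R$ define $f_k\in R\otimes\cO$ by
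$$\prod_{\mu\in\Lambda}\bigl(T-f(x+h\mu)\bigr)=\sum_kf_k(x)\,T^k.$$

\begin{prop}\label{prop:shift}
We have $\sum_kL(f)^k\,\hat b_j^*\,L(f_k)=0$.
\end{prop}
\begin{proof}
The skein $\hat b_j^*$ meets a thickened annular neighbourhood of $\gamma$ in a single strand. It is enough to prove the identity in the skein module of this solid torus, with the two ends of the strand fixed.

Embed the solid torus in a ball and pass a strand of color $V_\lambda$ through its hole. We do it so that the lower copy of $\gamma$ encircles only $V_\lambda$, while the upper copy encircles both strands. This maps the skein module to $\End_{\cat C}(U\otimes V_\lambda)$. In terms of \eqref{eq:PW} the map is given by the Drinfeld map $\bigoplus_\nu V_\nu\otimes V_\nu^*\to U_q\g$, followed by the action on $V_\lambda$. For generic $q$ the Drinfeld map is injective \cite{BS} and the modules $V_\lambda$ separate the elements of $U_q\g$. As the skein module is free over $\cO$, it suffices to check the identity for each $\lambda$.

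Put $x=\pm h(\lambda+\rho)$, the sign depending on the orientation of $\gamma$. The lower loop $L(f_k)$ acts by the scalar $f_k(x)$. On each simple summand of $U\otimes V_\lambda$ the upper loop $L(f)$ acts by $f(x+h\mu)$ for some $\mu\in\Lambda$. The identity follows from the definition of $f_k$.
\end{proof}

\section{Integrality of the level}

Let $\Sigma$ have genus at least three, with or without boundary. We fix a strict model of $\Sk(\Sigma)$ along $(h_n)$ and a non-separating simple closed curve $\gamma$. In its complement we choose subsurfaces $S\subset S'$, of genus one and two respectively, each with one boundary circle.

We replace each $H_n$ by a Hilbert space ultrapower. This changes neither norms nor spectra, and every point in the joint spectrum of finitely many commuting normal operators of the model becomes a joint eigenvalue. From now on $n$ is large, and we write $X$ for $\pi_n(X)$ and $h$ for $h_n$.

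Put $\alpha_0=-\theta$ and
$$\ell_0(x)=1-(x,\theta),\qquad\ell_i(x)=(x,\alpha_i^\vee)\quad(1\le i\le r).$$
The open alcove is $A=\{x\in\mathfrak t:\ell_i(x)>0\text{ for all }i\}$. For $x\in\mathfrak t$ let
$$[x]=(\chi_1(x),\dots,\chi_r(x))\in\C^r.$$
The fibres of $x\mapsto[x]$ are the orbits of the affine Weyl group, for which $\bar A$ is a fundamental domain. If $x\in A$, formula \eqref{eq:D} says that $(D_Uf)(x)$ is the integral of $f$ against the signed measure
\begin{equation}\label{eq:measure}
m^U_x=\sum_\mu\dim U_\mu\,\frac{\Delta(x+h\mu)}{\Delta(x)}\,\delta_{[x+h\mu]}
\end{equation}
on $\C^r$. We denote by $m^U_x(w)$ its mass at a point $w$.

\subsection{Localization on a handle}
We shall use Section \ref{sec:meridian} for the modules
\begin{equation}\label{eq:list}
U=\g^{\otimes3},\ V_{\omega_1},\ \dots,\ V_{\omega_r}.
\end{equation}
Each of them gives a skein $z$. Choose a regular point $u_0\in K^2$ at which none of the symbols $\sigma z$ vanishes, and rescale $z$ and $Y$ so that $|\sigma z(u_0)|^2>2$. Let $B\subset K^2$ be a closed ball around $u_0$ consisting of regular points. Let $y$ be a large multiple of $\sum_i(f_i-f_i(u_0))^2$, where the $f_i$ are real generators of the algebra of symbols on $\cM(S)=K^2/K$. Then $y(u_0)=0$, the set $\{y\le1\}$ is contained in the image of $B$, and
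\begin{equation}\label{eq:zy}
|\sigma z|^2+y\ge2
\end{equation}
for each of the skeins $z$. Choose $N=N^*\in\Sk(S)$ with $\sigma N=y$.

The operators $L(\chi_1),\dots,L(\chi_r),N$ are normal and commute. Let $\operatorname{Sp}_n\subset\C^r\times\R$ be their joint spectrum, and put
$$F_n(w)=\min\{t:(w,t)\in\operatorname{Sp}_n\},$$
with $F_n(w)=\infty$ if there is no such $t$. The function $F_n$ is lower semicontinuous. It measures how well an eigenvector of the Wilson loop can be localized near $u_0$.

\begin{prop}\label{prop:gap}
For large $n$, the function $F_n$ takes no value in the interval $(\frac12,1]$.
\end{prop}
\begin{proof}
Otherwise, after passing to a subsequence, there are points $w_n$ with $\frac12<F_n(w_n)\le1$. Let $\Pi_n$ be the joint spectral projection of the operators $L(\chi_j)$ for an open neighbourhood of $w_n$ on which $F_n>\frac12$. Since $S'$ is disjoint from $\gamma$, the ranges of the $\Pi_n$ carry a dominated model of $\Sk(S')$. On these ranges the minimum of the spectrum of $N$ lies in $[\frac12,1]$. By \eqref{eq:bottom}, the support $\cX_\omega\subset\cM(S')$ of this model satisfies
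\begin{equation}\label{eq:half}
\tfrac12\le\min_{\cX_\omega}y\le1.
\end{equation}

Write $\cM(S')=(K^2\times K^2)/K$, the first factor corresponding to $S$. The boundary holonomy of $(u,v)$ is $\psi(u)\psi(v)$, where $\psi:K^2\to K$ is the commutator. By \eqref{eq:half}, the support contains the class of a point $(u_1,v_1)$ with $u_1\in B$. The compact set
$$\{(u,v)\in B\times K^2:\psi(u)\psi(v)=\psi(u_1)\psi(v_1)\}$$
maps onto $B$ with connected fibres, so it is connected. Its points are regular and have the same boundary holonomy, so its image lies in a single leaf. By Proposition \ref{prop:leaves} this image is contained in $\cX_\omega$. But it contains a point with $u=u_0$, where $y=0$. This contradicts \eqref{eq:half}.
\end{proof}

We call $w\in\C^r$ \emph{good} (for the given $n$) if $F_n(w)\le\frac12$.

\begin{prop}\label{prop:step}
Let $c>0$. For all large $n$ the following holds, for every $U$ in \eqref{eq:list}, every $x\in A$ such that $[x]$ is good, and every $w\in\C^r$.
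\begin{enumerate}
\item We have $m^U_x(w)\ge-c$.
\item If $m^U_x(w)\ge c$ then $w$ is good.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\xi$ be a unit joint eigenvector with eigenvalue $([x],t)$, where $t\le\frac12$. By \eqref{eq:zy} we have $z^*z+N\ge2-o(1)$, so $\|z\xi\|\ge1$. Here and below the error terms are bounded in terms of finitely many fixed skeins, so they are uniform in $x$, $w$ and $\xi$.

Let $P_w$ be the projection on the joint eigenspace of $L(\chi_1),\dots,L(\chi_r)$ with eigenvalue $w$, and put $\zeta_j=P_w\hat b_j^*\xi$. We claim that
\begin{equation}\label{eq:point}
\sum_{i,j}\hat b_i\,Y_{ij}\,\zeta_j=m^U_x(w)\,z\xi.
\end{equation}
By Proposition \ref{prop:shift}, applied to $f=\chi_1,\dots,\chi_r$, the vector $\hat b_j^*\xi$ is a sum of joint eigenvectors whose eigenvalues lie in the finite set
$$\Xi=\prod_{k=1}^r\{\chi_k(x+h\mu):\mu\in\Lambda\}\subset\C^r.$$
This set also carries $m^U_x$, so both sides of \eqref{eq:point} vanish if $w\notin\Xi$. If $w\in\Xi$, its indicator function on $\Xi$ is the restriction of a polynomial $f$ of degree less than $|\Lambda|$ in each $\chi_k$. Such polynomials form a fixed finite-dimensional space, so for large $n$ the identity \eqref{eq:meridian} holds in the model for all of them. Applying it to $\xi$ gives \eqref{eq:point}.

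Take the inner product of \eqref{eq:point} with $z\xi$. We have $[z^*,\hat b_i]=O(h)$ by \eqref{eq:Dirac}, and $P_w$ commutes with $z^*Y_{ij}$. Therefore
$$m^U_x(w)\,\|z\xi\|^2=\sum_{i,j}\la\zeta_i,z^*Y_{ij}\zeta_j\ra+O(h).$$
The matrix $(z^*Y_{ij})$ has a non-negative symbol and the $\zeta_j$ are bounded. The real part of the right hand side is thus at least $-o(1)$, which proves part 1.

Suppose now that $m^U_x(w)\ge c$. By \eqref{eq:point} there is a $j$ with $\|\zeta_j\|\ge c'$, where $c'>0$ is independent of $n$, $x$ and $w$. On the other hand
$$(N-t)\zeta_j=P_w[N,\hat b_j^*]\xi=O(h).$$
The restriction of $N$ to the range of $P_w$ thus has a spectral value within $O(h)$ of $t$. Hence $F_n(w)\le t+O(h)\le1$, and Proposition \ref{prop:gap} gives $F_n(w)\le\frac12$.
\end{proof}

Notice that the estimates do not depend on the distances between the points of $\Xi$. This is the reason why we shall get an exact integrality condition, rather than an asymptotic one.

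\subsection{Walking to the walls}

\begin{thm}\label{thm:level}
Let $\Sigma$ have genus at least three, and suppose that $\Sk(\Sigma)$ has a strict model along $(h_n)$. Then the following holds for all large $n$.
\begin{enumerate}
\item The number $\kappa=1/h_n$ is an integer.
\item The joint spectrum of the Wilson loops $L(\chi_1),\dots,L(\chi_r)$ along a given non-separating simple closed curve contains the points $[(\lambda+\rho)/\kappa]$ for all $\lambda\in P_\kappa$.
\end{enumerate}
\end{thm}
\begin{proof}
We first find one good point. Fix $x_*\in A$. There is a flat connection on $\Sigma$ which restricts to $u_0$ on $S$ and whose holonomy along $\gamma$ has the class $[x_*]$: we use the second handle of $S'$ to cancel the commutator of $u_0$, and give trivial holonomy to the remaining standard generators other than $\gamma$. As the model is strict, \eqref{eq:bottom} shows that $\operatorname{Sp}_n$ contains points tending to $([x_*],0)$. Their first components lie in the real form of $\C^r$ on which the characters of dual modules are complex conjugate. The map $x\mapsto[x]$ is an open embedding of $A$ in this real form. For large $n$ we thus get points $x_n\in A$ such that $[x_n]$ is good and $x_n\to x_*$.

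We claim that
\begin{equation}\label{eq:integral}
\ell_i(x_n)/h\in\mathbb Z\qquad(0\le i\le r)
\end{equation}
for large $n$. Fix $i$, and fix $\epsilon>0$ smaller than all the numbers $\ell_j(x_*)$. Consider the compact set
$$C=\{x:\ell_i(x)\ge0,\ \ell_j(x)\ge\epsilon\text{ for }j\neq i\}.$$
It meets no reflecting hyperplane of the affine Weyl group other than the wall $\ell_i=0$. On a neighbourhood of $C$, the function $\Delta$ is therefore $\ell_i$ times a smooth positive function, and two distinct points have the same image in $\C^r$ only if they are exchanged by the reflection in this wall.

Take $U=\g^{\otimes3}$. Its weights lie in the root lattice and include $-\alpha_i$ and $-3\alpha_i$. Let $x\in C$, and suppose that $\nu=\ell_i(x)/h$ is not an integer. The reflection sends $x$ to $x-h\nu\alpha_i$, and $\nu\alpha_i$ is not in the root lattice. The points $[x+h\mu]$ in \eqref{eq:measure} are thus distinct. Since $\ell_i(x-h\alpha_i)=\ell_i(x)-2h$, we get
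\begin{equation}\label{eq:mass}
m^U_x\bigl([x-kh\alpha_i]\bigr)=\dim U_{-k\alpha_i}\;\frac{\nu-2k}{\nu}\;\bigl(1+O(h)\bigr)\qquad(k=1,3),
\end{equation}
uniformly in $x$.

Now suppose that \eqref{eq:integral} fails for this $i$, and use Proposition \ref{prop:step} with $c=\frac14$. We start at $x=x_n$, where $\nu$ is large. As long as $\nu\ge4$, the mass \eqref{eq:mass} with $k=1$ is at least $\frac14$, so $[x-h\alpha_i]$ is again good. This step lowers $\nu$ by $2$. It does not lower any other $\ell_j$, because the off-diagonal entries of the affine Cartan matrix are non-positive, so we stay in $C$. After finitely many steps we reach a good point at which $\nu$ is not an integer and $2<\nu<4$. There the mass \eqref{eq:mass} with $k=3$ is less than $-\frac14$. This contradicts part 1 of Proposition \ref{prop:step}, and \eqref{eq:integral} is proved.

We have $\theta=\sum_{i\ge1}a_i\alpha_i^\vee$ with integers $a_i$, so $\ell_0+\sum_{i\geq1} a_i\ell_i=1$. Evaluating at $x_n$ and dividing by $h$ proves part 1.

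For part 2, write $x_\lambda=(\lambda+\rho)/\kappa$. By \eqref{eq:integral}, $x_n=x_\lambda$ for some $\lambda\in P_\kappa$. The function $\Delta$ is anti-invariant under the affine Weyl group. Collecting the terms of \eqref{eq:measure} along its orbits gives the alternating sum of weight multiplicities which computes the fusion rules \cite{AP}. Thus
$$m^U_{x_\lambda}([x_{\lambda'}])=\dim\Hom_{\cat C_\kappa}(V_{\lambda'},U\otimes V_\lambda)\;\frac{\Delta(x_{\lambda'})}{\Delta(x_\lambda)}\qquad(\lambda,\lambda'\in P_\kappa).$$
Let $\lambda'=\lambda\pm\omega_j$, and take $U=V_{\omega_j}$ or its dual accordingly. The first factor is then at least $1$. For each positive root $\alpha$, the number $(\alpha,x_{\lambda'})$ lies in $[h/3,1-h]$ and differs from $(\alpha,x_\lambda)$ by $O(h)$. The second factor is therefore bounded below by a positive constant depending only on $K$. By Proposition \ref{prop:step}, if $[x_\lambda]$ is good then so is $[x_{\lambda'}]$. Every element of $P_\kappa$ is connected to $0$ by such steps, so all the points $[x_\lambda]$ are good.
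\end{proof}

Together with Theorem \ref{thm:exist} and Corollary \ref{cor:boundary}, this gives the result announced in the introduction.

\begin{cor}
Let $K$ be compact, simple and simply connected, and let $\Sigma$ be a compact connected oriented surface of genus at least three. Then $\Sk(\Sigma)$ has a strict model along $(h_n)$ if and only if $1/h_n$ is an integer for all large $n$. In particular, the deformation quantization of $\cM(\Sigma)$ cannot be completed to a continuous field of $C^*$-algebras over an interval $[0,\epsilon)$ with fibre $C(\cM(\Sigma))$ at $0$.
\end{cor}

\begin{rem}
If $\Sigma$ is closed, Proposition \ref{prop:leaves} shows that strictness can be weakened in Theorem \ref{thm:level}. It is enough that the model be dominated and that each of its supports contain a regular point. In other words, a dominated model at non-integer levels must concentrate on the non-regular points of $\cM(\Sigma)$.

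We conjecture that Theorem \ref{thm:level} also holds for the closed surface of genus two. Its second part suggests moreover that every strict model for a closed surface of genus at least two contains $\cH_\kappa(\Sigma)$ as a direct summand for large $n$. This would be a Stone--von Neumann theorem for Chern--Simons theory.
\end{rem}

\end{document}
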